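# One detector determines a cubic wave system on the whole causal diamond

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a cubic wave equation on a vector bundle over a globally hyperbolic spacetime of dimension at least three. Sources are placed in an arbitrary open set Ω, and for each source one real number is recorded by a fixed detector h. We prove that these data determine the manifold, the bundle, the metric, the connection, the potential, the nonlinearity and the detector on $I^+(\Omega)\cap I^-(\operatorname{supp}h)$, up to the natural gauge. Both the region and the gauge are optimal. The source set and the detector may be arbitrarily small and arbitrarily far apart, and nothing is assumed about cut points. This extends the theorem of Oksanen and Zhang, who recover a Hermitian connection on a known spacetime from the full source-to-solution map of a timelike tube.

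## 1. Introduction

### 1.1 Setting

A *system* $(M,g,E,P,N)$ consists of the following smooth objects.

* $(M,g)$ is a time-oriented globally hyperbolic Lorentzian manifold of dimension $n\ge3$ and signature $(-,+,\dots,+)$. We write $p(\xi)=g^{-1}(\xi,\xi)$.
* $E\to M$ is a real vector bundle of rank $m\ge1$. Complex bundles are regarded as real ones.
* $P$ is a second order operator on $E$ with principal symbol $p\cdot\mathrm{id}$. Equivalently, $P=\Box_{g,\nabla}+V$ with $\Box_{g,\nabla}=-\operatorname{tr}_g\nabla\nabla$, for a unique connection $\nabla$ and a unique endomorphism $V$ [BGP, §1.5].
* $N(u)=-\frac16B(u,u,u)$, where $B:E\times E\times E\to E$ is a symmetric trilinear bundle map such that, in every fibre:

 **(N1)** if $0\ne\ell\in E_x^*$ and $0\neq a\in E_x$, then $\ell(B(a,\cdot,\cdot))\ne0$;

 **(N2)** the vectors $B(c,c,B(c,c,c))$, $c\in E_x$, span $E_x$.

These conditions hold for $N(u)=q(x)|u|^2u$ with $q$ real and nowhere zero. Indeed, $\ell(B(a,c,c))$ is then a nonzero multiple of $2\langle a,c\rangle\ell(c)+|c|^2\ell(a)$. This is nonzero at $c=a$ if $\ell(a)\ne0$, and otherwise it is a product of two nonzero linear forms in $c$. Also $B(c,c,B(c,c,c))=36q^2|c|^4c$.

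Let $u_f$ be the forward solution of
$$Pu+N(u)=f,\qquad \operatorname{supp}u\subset J^+(\operatorname{supp}f).$$
For $f$ near zero in a finite-dimensional subspace of $C_c^\infty(M;E)$, it exists on the causal past of any given compact set and depends smoothly on $f$. This is the standard consequence of energy estimates and the implicit function theorem.

A *detector* is a functional of one of two kinds:

* a *smooth detector* $h(u)=\int_M\langle h,u\rangle$, where $h$ is a smooth compactly supported $E^*$-valued density;
* a *curve detector* $h(u)=\int\langle\ell(s),u(\omega(s))\rangle\,ds$, where $\omega$ is a smooth timelike curve defined on an open interval and $\ell$ is a smooth compactly supported section of $\omega^*E^*$.

Consider two systems, indexed by $j=1,2$. An *equivalence* between open sets $A_j\subset M_j$ is a triple $(\Psi,\Phi,\Theta)$. Here $\Psi:A_1\to A_2$ is a diffeomorphism preserving time orientation, with $\Psi^*g_2=\rho g_1$ for a positive function $\rho$. The map $\Phi$ is a bundle isomorphism over $\Psi$, and $\Theta=\rho^{-1}\Phi$. We require
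$$P_2\Phi u=\Theta P_1u,\qquad N_2(\Phi u)=\Theta N_1(u)$$
for all sections $u$ over $A_1$. Thus $\Phi$ transforms solutions and $\Theta$ transforms sources.

We say that the systems *share* an open set $\Omega$ if a nonempty open subset of $M_1$ is identified with one of $M_2$, together with the bundles over them. The coefficients need not agree there.

### 1.2 Results

**Theorem 1.** *Let two systems share an open set $\Omega$. Let $h_j$ be a detector for system $j$, and put*
$$D_j=I^+(\Omega)\cap I^-(\operatorname{supp}h_j)\subset M_j .$$
*The following are equivalent.*

*(a) For each $f\in C_c^\infty(\Omega;E)$, we have $h_1(u^1_{\varepsilon f})=h_2(u^2_{\varepsilon f})$ for all small $\varepsilon$.*

*(b) We have $\Omega\cap D_1=\Omega\cap D_2$, and there is an equivalence from $D_1$ onto $D_2$ such that $\Psi$ and $\Theta$ are the identity over $\Omega\cap D_1$ and $h_2(\Phi w)=h_1(w)$ for all $w\in C_c^\infty(D_1;E_1)$.*

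*The equivalence in (b) is unique.*

**Corollary 2.** *Let two systems share arbitrary open sets $\Omega$ and $\Omega_{\rm out}$. Suppose that for each $f\in C_c^\infty(\Omega;E)$ and each compact subset of $\Omega_{\rm out}$, we have $u^1_{\varepsilon f}=u^2_{\varepsilon f}$ on that subset for small $\varepsilon$. Then there is an equivalence between the sets $D_j=I^+(\Omega)\cap I^-(\Omega_{\rm out})$. The maps $\Psi,\Theta$ are the identity over $\Omega\cap D_1$, and $\Psi,\Phi$ are the identity over $\Omega_{\rm out}\cap D_1$.*

**Corollary 3.** *Assume Theorem 1(a) or the hypothesis of Corollary 2. Suppose that the $E_j$ are Hermitian bundles, $N_j(u)=|u|^2u$, and $P_j=\Box_{g_j,\nabla^{(j)}}+V_j$ with complex-linear connections. Suppose that the identification over $\Omega$ is isometric and unitary. Then $\mathsf U=\rho^{1/2}\Phi$ is unitary, equals the identity over $\Omega\cap D_1$, and on $D_1$*
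$$\nabla^{(1)}=\mathsf U^*\nabla^{(2)}+\tfrac{n-4}{4}\,d\log\rho,\qquad V_1-c_nR_1=\rho\,\mathsf U^{-1}(V_2-c_nR_2)\mathsf U. \tag{1.1}$$
*Here $R_j$ is the scalar curvature and $c_n=\frac{n-2}{4(n-1)}$. Moreover:*

*(i) If both connections are Hermitian, then $\nabla^{(1)}=\mathsf U^*\nabla^{(2)}$. If also $n\ne4$, then $\Psi$ is an isometry and $V_1=\mathsf U^{-1}V_2\mathsf U$.*

*(ii) If the two systems have the same spacetime and $\Omega$ is identified with itself, then $\Psi=\mathrm{id}$, $\nabla^{(1)}=\mathsf U^*\nabla^{(2)}$ and $V_1=\mathsf U^{-1}V_2\mathsf U$. The connections need not be Hermitian.*

### 1.3 Previous results and what is new

Kurylev, Lassas and Uhlmann [KLU] introduced the use of nonlinear wave interactions to recover a spacetime; see also [LUW]. The strongest earlier results I know in the directions treated here are the following.

* **Connections.** Chen, Lassas, Oksanen and Paternain [CLOP] recovered a Hermitian connection on Minkowski space. Oksanen and Zhang [OZ] did so on any known globally hyperbolic spacetime. They take a trivial bundle and $V=0$, use the full source-to-solution map of a timelike tube $\mho$, and assume that the connection is known in $\mho$.
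* **Potentials.** Feizmohammadi and Oksanen [FO] recovered a scalar potential on a known spacetime. Chen, Lu and Zhang [CLZ] recovered scalar analytic nonlinearities, including the linear term, on a known spacetime without null cut points.
* **Separated sources and receivers.** Feizmohammadi, Lassas and Oksanen [FLO] recovered the metric, up to gauge, for scalar equations from tubes around two timelike segments. The receiver segment must start outside the causal future of the source segment's initial point, and end outside the chronological future of its final point. They identify $I^+(\Omega)\cap I^-(\Omega_{\rm out})$ as the optimal region and recover a slightly smaller one.
* **Small observation sets.** Nursultanov, Oksanen and Tzou [NOT], extending [T], recovered the conformal class for $\Box_gu+u^3=f$ in dimension four from the whole trace of $u$ on a timelike curve. Their sources fill a tube around that curve. One-dimensional boundary measurements were used in [LLPT] to recover the coefficient of a nonlinearity.

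Related results use scattering data [AILT, HSUZ], or linear boundary data on a known spacetime [GO].

The main theorem of [OZ] follows from Corollary 3(ii) with $\Omega=\Omega_{\rm out}=\mho$, since $J^\pm(\mho)=I^\pm(\mho)$ for open $\mho$. Theorem 1 goes beyond the results above in three ways.

1. **The position of sources and receivers is unrestricted.** In the source-to-solution results above, each recovered point is joined by light rays to both the source set and the receiver set. Take instead tiny neighbourhoods of two timelike related events in Minkowski space. Only a thin neighbourhood of the equator of their diamond has that property, yet Theorem 1 recovers the whole diamond. To my knowledge this is new even for a scalar potential on Minkowski space.
2. **All coefficients are unknown simultaneously.** This includes the topology of the manifold and the bundle, a possibly non-unitary connection, and a matrix potential. No coefficient is assumed known in $\Omega$.
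3. **One real number is measured per source,** by a detector that is itself unknown.

The theorem concerns uniqueness for homogeneous cubic nonlinearities. No stability estimate is claimed.

### 1.4 Method

We enlarge, step by step, the class of pairs of sources that the two detectors cannot distinguish. Five interacting Gaussian beams produce a point source in the high-frequency limit, and superpositions of these launch new beams. The beams may refocus and produce unwanted further sources. Proposition 7 shows that these form a triangular system, so they can be eliminated.

Higher order linearization and artificial point sources come from [KLU]. The use of nearly parallel null covectors comes from [CLOP], and interacting Gaussian beams are used in [FO, FLO]. Auxiliary waves confined to the source region appear in [NOT], and a layer stripping procedure appears in [HSUZ]. Our enlargement of the source space is in the spirit of saturation in control theory [AS]. The order argument in Section 7 is in the spirit of [MP].

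**Detectors are smooth in Sections 2–8.** Section 9 treats curve detectors.

## 2. Preliminaries

### 2.1 Geometry

We use standard causality theory [ON, BS]. There is a smooth Cauchy temporal function $t$, which parametrizes every inextendible null geodesic. The relation $\le$ is a closed partial order. For compact $A,A'$, the sets $J^\pm(A)$ are closed with interiors $I^\pm(A)$, and $J^+(A)\cap J^-(A')$ is compact. Sufficiently small pieces of a spacelike hypersurface are acausal.

Geodesics are called *distinct* if their maximal extensions have different images. We need three further facts.

**(G1)** Distinct null geodesics meet in a closed discrete set. Suppose they depend smoothly on a parameter $q$ and meet at $z_0$ when $q=q_0$. Then there is a smooth map $z(q)$ such that, for $q$ near $q_0$, their only possible intersection near $z_0$ is $z(q)$.

Indeed, the geodesics are not tangent. So some coordinate of $\gamma^1_q(t)-\gamma^2_q(t)$ has nonzero $t$-derivative, and the implicit function theorem applies.

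**(G2)** If $x\ll y$, a broken future null geodesic joins $x$ to $y$.

To see this, follow any null geodesic from $x$ until it reaches $J^-(y)\setminus I^-(y)$. That point is $y$ or is joined to $y$ by a null geodesic.

**(G3)** Two equivalences on a connected open set coincide if they agree on a nonempty open subset.

In dimension $n\ge3$, a conformal map is determined by its 2-jet at a point [K], so the maps $\Psi$ agree. Then $\Phi^{-1}\Phi'$ commutes with $P_1$. It is therefore parallel for the connection of $P_1$, and so it is the identity.

### 2.2 The tree expansion

Let $G$ be the forward Green operator of $P$ [BGP, Ch. 3]. Its transpose $G^t$ is the backward Green operator of $P^t$. Bold letters denote finite lists of smooth compactly supported sources. Put
$$u[F_1,\dots,F_k]=\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_k}u_{\varepsilon_1F_1+\dots+\varepsilon_kF_k}\big|_{\varepsilon=0},\qquad \Lambda[\mathbf F]=h(u[\mathbf F]).$$
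These expressions are symmetric and multilinear, and we extend them complex-multilinearly. Differentiating the equation gives
$$u[F]=GF,\qquad u[\mathbf F]=\sum GB(u[\mathbf F'],u[\mathbf F''],u[\mathbf F''']). \tag{2.1}$$
The second formula is for lists of length greater than one. Its sum is over unordered partitions into three nonempty sublists.

Thus $\Lambda[F_1,\dots,F_k]$ is a sum over trees with leaves $h,F_1,\dots,F_k$ and inner vertices of valence four. Each edge carries $G$, directed towards $h$, and each inner vertex carries $B$. A tree can be evaluated as an integral at any chosen inner vertex, by using $G^t$ and transposes of $B$ along the path from $h$ to that vertex.

Let $K=J^-(\operatorname{supp}h)$ and $X=I^-(\operatorname{supp}h)$. Transposition also gives
$$\Lambda[F,\mathbf H]=\int\langle v[\mathbf H],F\rangle . \tag{2.2}$$
Here $v[\mathbf H]$ is a smooth $E^*$-valued density supported in $K$, and $v[\emptyset]=G^th$. We use (2.2) to define $\Lambda[\mu,\mathbf H]$ for a finite sum $\mu$ of point sources $c\,\delta_z$, where $\delta_z$ is normalized by the volume of $g$.

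Only vertices in the compact set $K\cap J^+(\bigcup_k\operatorname{supp}F_k)$ contribute to a tree. When estimating trees we may therefore cut $B$ off outside a neighbourhood of this set. All Green operators then act on compactly supported sections.

## 3. Two high-frequency limits

An *amplitude* is a smooth section with an expansion $a\sim a_0+\lambda^{-1}a_1+\cdots$ as $\lambda\to\infty$. The sign $\equiv$ denotes equality up to $O(\lambda^{-\infty})$ in $C^\infty_{\rm loc}$. We have
$$P(e^{i\lambda\varphi}b)=e^{i\lambda\varphi}\big(\lambda^2p(d\varphi)b-i\lambda L_\varphi b+Pb\big), \tag{3.1}$$
where $L_\varphi$ is $2\nabla_{\operatorname{grad}\varphi}$ plus a term of order zero.

### 3.1 Noncharacteristic oscillations

Let $\operatorname{Im}\varphi\ge0$, let $a$ have compact support, and suppose that $p(d\varphi)\ne0$ on $\operatorname{supp}a\cap\{\operatorname{Im}\varphi=0\}$. Near that set, solve (3.1) recursively by dividing by $p(d\varphi)$. Since $GP=\mathrm{id}$ on $C_c^\infty$, this gives
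$$G(e^{i\lambda\varphi}a)\equiv\lambda^{-2}e^{i\lambda\varphi}b,\qquad b_0=a_0/p(d\varphi)\ \text{ near that set}, \tag{3.2}$$
with $b$ compactly supported. The same holds for $G^t$.

**Lemma 4.** *Let $\psi$ be real, with $p(d\psi)\ne0$ on an open set containing the supports of $w_1,w_2,w_3\in C_c^\infty(M;E)$. For every list $\mathbf H$,*
$$\lambda^6\Lambda[e^{i\lambda\psi}w_1,e^{i\lambda\psi}w_2,e^{-2i\lambda\psi}w_3,\mathbf H]\to\int\frac{\langle v[\mathbf H],B(w_1,w_2,w_3)\rangle}{4\,p(d\psi)^3}, \tag{3.3}$$
$$\lambda^4\Lambda[e^{i\lambda\psi}w_1,e^{-i\lambda\psi}w_2,\mathbf H]\to\sum_{\substack{\mathbf H=\mathbf H'\sqcup\mathbf H''\\ \mathbf H'\ne\emptyset}}\int\frac{\langle v[\mathbf H''],B(w_1,w_2,u[\mathbf H'])\rangle}{p(d\psi)^2}. \tag{3.4}$$

*Proof.* No nonempty proper sublist of $(1,1,-2)$ or of $(1,-1)$ has sum zero. Evaluate a tree towards $h$. By (3.2), each edge carrying some but not all of the oscillating sources contributes a factor $\lambda^{-2}$. The other edges carry amplitudes without oscillation.

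The leading trees are therefore those in which all oscillating leaves meet at one vertex. Their sums are the stated limits. ∎

### 3.2 Gaussian beams

Let $\beta\subset T^*M\setminus0$ be an inextendible null bicharacteristic over a geodesic $\gamma$. Its covectors may have either time orientation. A *beam phase* is a smooth complex function $\varphi$, defined on an open set meeting $\gamma$ in an interval, such that:

* on $\gamma$, we have $\varphi=0$, $d\varphi$ is the covector of $\beta$, and $p(d\varphi)$ vanishes to infinite order;
* $\operatorname{Im}\varphi>0$ off $\gamma$, and the Hessian of $\operatorname{Im}\varphi$ is positive definite transversally to $\gamma$.

We use the classical construction of such phases [R; see also FO]. Prescribe the Taylor series of $\varphi$ on a hypersurface transversal to $\gamma$, with the required 1-jet and with positive imaginary Hessian. The Taylor series along all of $\gamma$ is then determined by a Riccati equation and linear ODEs. The Riccati equation is globally solvable and preserves positivity, also through conjugate points.

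In particular, a local beam phase agrees to infinite order on $\gamma$ with a beam phase defined on $M$. Replacing one by the other changes $e^{i\lambda\varphi}$ by $O(\lambda^{-\infty})$.

For a global beam phase and a compactly supported amplitude $a$,
$$G(e^{i\lambda\varphi}a)\equiv\lambda^{-1}e^{i\lambda\varphi}b. \tag{3.5}$$
To obtain $b$, solve $-iL_\varphi b_k+Pb_{k-1}=a_k$ to infinite order on $\gamma$, with $b_{-1}=0$ and zero data in the past. These are linear ODEs for the Taylor coefficients. Borel summation and energy estimates give (3.5), and $b$ can be supported in any neighbourhood of $\gamma$. The same holds for $G^t$, with zero data in the future.

A *beam source on $\beta$* is a family $F\equiv\lambda e^{i\lambda\varphi}a$ with fixed compact support. Then $GF\equiv e^{i\lambda\varphi}b$. We call $b_0|_\gamma$ the *polarization*. The following properties come directly from the construction.

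**(B1)** $GF\equiv0$ off $\gamma$, and also near points of $\gamma$ that precede the source.

**(B2)** Let $a=\chi Qe$, where $Q$ is a local frame, $e\in\mathbb C^m$, and $\chi\ge0$ is a cutoff that is positive at a point of $\gamma$ and has sufficiently small support. At every point of $\gamma$ after the source, the polarization is an invertible linear function of $e$. This follows by variation of constants.

**(B3)** A bundle map over a conformal embedding takes a beam source to a beam source on the corresponding bicharacteristic. This holds because the conditions on the phase are conformally invariant.

**Lemma 5.** *Let $F_1,\dots,F_5$ be beam sources on bicharacteristics over pairwise distinct geodesics. For every list $\mathbf H$,*
$$\lambda^{2+n/2}\Lambda[F_1,\dots,F_5,\mathbf H]\to\Lambda[\mu,\mathbf H],$$
*where $\mu$ is independent of $\mathbf H$ and is given by*
$$\mu=\sum_z C_z\sum_{\{\alpha_1,\alpha_2\}}\frac{B\big(b^{\alpha_1},b^{\alpha_2},B(b^{\alpha_3},b^{\alpha_4},b^{\alpha_5})\big)}{p(\xi_{\alpha_1}+\xi_{\alpha_2})}\;\delta_z . \tag{3.6}$$
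*The outer sum is over the points $z\in K$ where all five geodesics meet and their covectors satisfy $\xi_1+\dots+\xi_5=0$. Only finitely many terms are nonzero. The inner sum is over the two-element subsets of $\{1,\dots,5\}$, with complement $\{\alpha_3,\alpha_4,\alpha_5\}$. The $b^\alpha$ are the polarizations at $z$. The number $C_z$ is nonzero and depends smoothly on $z$ and the Hessians of the phases there.*

*Proof.* Fix a tree. Orient each edge towards the side containing at least three of the five beam leaves. This orientation has a sink, which is an inner vertex. Each of the four branches at the sink contains at most two beam leaves. We evaluate the tree at the sink.

Call the number of beam leaves on the far side of an edge its *weight*. The edge of a beam leaf produces $e^{i\lambda\varphi_\alpha}$ times an amplitude. For the other edges there are three cases.

* An edge of weight zero carries a smooth section independent of $\lambda$.
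* An inner edge of weight one contributes $\lambda^{-1}$, by (3.5).
* An edge of weight two contributes $\lambda^{-2}$, by (3.2). Indeed, $\operatorname{Im}(\varphi_\alpha+\varphi_{\alpha'})$ vanishes only where the two geodesics meet, and the sum of two non-proportional null covectors is not null.

Up to $O(\lambda^{-\infty})$, the tree therefore has value
$$\lambda^{-s}\int e^{i\lambda(\varphi_1+\dots+\varphi_5)}a,$$
where $a$ is a compactly supported amplitude and $s$ is the total weight of the inner edges.

The imaginary part of this phase vanishes only at common points of the five geodesics. There the phase is zero and its imaginary Hessian is positive definite. We apply stationary phase [H, Theorems 7.7.1 and 7.7.5]. Points with $\sum\xi_\alpha\ne0$ contribute $O(\lambda^{-\infty})$ to the integral. Each remaining point contributes $\lambda^{-n/2}(C_za_0(z)+O(\lambda^{-1}))$.

Some branch contains two beam leaves, so $s\ge2$. Suppose $s=2$. Then exactly one inner edge has weight two and none has weight one. So three beam leaves are attached directly to the sink. The other two are attached directly to the other end of the edge of weight two. The remaining branch at that end contains $h$ and all of $\mathbf H$.

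The sum over all such remaining branches is $v[\mathbf H]$. The leading term of (3.2) now gives (3.6). ∎

## 4. Silent sources

Assume Theorem 1(a) throughout Sections 4–7. Regard the two systems as a single system on
$$M=M_1\sqcup M_2,\qquad h=(h_1,-h_2).$$
Write $X_j=X\cap M_j$, and use subscripts for the two components of a section.

Call a real linear space of smooth compactly supported sources *silent* if $\Lambda[\mathbf F]=0$ for every nonempty list $\mathbf F$ from it. By (a) and the polarization identity, $\{(f,f):f\in C_c^\infty(\Omega;E)\}$ is silent. By Zorn's lemma it lies in a maximal silent space $\mathcal C$, which we fix.

Let $\mu$ be a smooth source or a finite sum of point sources. Call $\mu$ *reachable* if the function $\mathbf H\mapsto\Lambda[\mu,\mathbf H]$ lies in the closure, under pointwise convergence, of the complex span of the functions
$$\mathbf H\mapsto\Lambda[\mathbf F,\mathbf H],\qquad \mathbf F\text{ a nonempty list from }\mathcal C .$$
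Here $\mathbf H$ ranges over **all** lists of smooth sources on $M$, including the empty list. Reachable sources form a linear space that is closed under complex conjugation.

**Lemma 6.** *Every smooth real reachable source belongs to $\mathcal C$.*

*Proof.* Let $F$ be such a source. We show that $\Lambda$ vanishes on every nonempty list made of $k$ copies of $F$ and some elements of $\mathcal C$. This holds for $k=0$.

For $k\ge1$, write the list as $(F,\mathbf H)$. Its value is a limit of linear combinations of values $\Lambda[\mathbf F,\mathbf H]$, and these vanish by induction. Hence $\mathcal C+\mathbb RF$ is silent, and maximality gives $F\in\mathcal C$. ∎

In particular, $\mathcal C$ contains all sources supported outside $K$. We make two more definitions.

* An open set $U$ is *mute* if $C_c^\infty(U;E)\subset\mathcal C$.
* A *match* is a bundle isomorphism $\Theta:E_1|_U\to E_2|_{U'}$, over a diffeomorphism $\Psi:U\to U'$ of open sets, such that $F+\Theta F\in\mathcal C$ for all $F\in C_c^\infty(U;E_1)$.

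The identification over $\Omega$ is a match. All statements below also hold with the two systems interchanged.

## 5. Moving sources along light rays

**Proposition 7.** *Let $U\subset M_1$ be open. Assume one of the following:*

* *$U$ is mute; in this case put $\nu=1$.*
* *$U$ is the domain of a match whose base map $\Psi$ is conformal and preserves time orientation; in this case put $\nu=2$.*

*Let $y_0\in X_1$ be the endpoint of a nonconstant future null geodesic starting in $U$. Then every neighbourhood of $y_0$ contains a nonempty open set $W$ with the following properties.*

*1. There are integers $r_j\ge0$ and open embeddings $\sigma_{jk}:W\to X_j$, for $1\le j\le\nu$ and $1\le k\le r_j$, with disjoint images. One of the $\sigma_{1k}$ is the inclusion.*

*2. For every $l\ge1$ there are bundle maps $\Theta^l_{jk}:E_1|_W\to E_j$ over $\sigma_{jk}$, for $l\le k\le r_j$. They are fibrewise invertible when $k=l$, and*
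$$\sum_{j\le\nu}\ \sum_{k=l}^{r_j}\Theta^l_{jk}F\in\mathcal C\qquad\text{for all }F\in C_c^\infty(W;E_1). \tag{5.1}$$

*Proof.* **Step 1: configurations of five rays.** Choose a small compact spacelike hypersurface $\Sigma_1\subset U$ with the initial point of the geodesic in its interior. If $\nu=2$, put $\Sigma_2=\Psi(\Sigma_1)$. We may assume that each $\Sigma_j$ is acausal.

Choose a nonempty open set $\Gamma$ of nonzero null covectors, invariant under multiplication by $\mathbb R\setminus0$, with two properties. Its base points lie in $X_1$ and in the given neighbourhood of $y_0$. For each $\zeta\in\Gamma$, the bicharacteristic $\beta_1(\zeta)$ through $\zeta$ passes over the interior of $\Sigma_1$ at an earlier time.

If $\nu=2$, transfer the covector at that crossing by $\Psi$, and let $\beta_2(\zeta)$ be the bicharacteristic through the result. By acausality, distinct geodesics in $M_1$ give distinct geodesics in $M_2$.

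Let $\mathcal T$ be the set of $\tau=(y,\xi_1,\dots,\xi_5)$ such that the $\xi_\alpha\in\Gamma\cap T_y^*M_1$ are pairwise non-proportional and
$$\sum_\alpha\xi_\alpha=0,\qquad \kappa(\tau):=\sum_{\alpha<\alpha'}\frac1{p(\xi_\alpha+\xi_{\alpha'})}\ne0 .$$
The null cone has different tangent hyperplanes at non-proportional covectors. So $(\xi_4,\xi_5)\mapsto\xi_4+\xi_5$ is a submersion on non-proportional null pairs. Hence $\mathcal T$ is a manifold, and $\tau\mapsto(y,\xi_1,\xi_2,\xi_3)$ is a submersion into the space of triples of null covectors with a common base point.

We check that $\mathcal T$ is nonempty. Choose four pairwise non-proportional elements of $\Gamma$ in a three-dimensional Lorentzian subspace of one cotangent space. Any three are independent, since a plane contains at most two null lines. After rescaling, they satisfy $\eta+\eta_3+\eta_4+\eta_5=0$.

Take non-proportional null covectors $\xi_1,\xi_2$ tending to $\eta/2$, and put $\xi_3=\eta_3$. By the submersion property there are null $\xi_4\to\eta_4$ and $\xi_5\to\eta_5$ making the sum zero. One term of $\kappa$ then blows up and the other nine stay bounded. So eventually $\kappa\ne0$.

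**Step 2: the refocusing points.** Let $Z_j(\tau)$ be the set of points of $K\cap J^+(\Sigma_j)$ over which all five $\beta_j(y,\xi_\alpha)$ pass with covectors summing to zero. By (G1) and compactness, it is finite. Also $y\in Z_1(\tau)$.

Choose $\tau_*\in\mathcal T$, with base point $y_*$, that **minimizes** $\sum_j\#Z_j(\tau)$. As $\tau\to\tau_*$, the points of $Z_j(\tau)$ can accumulate only at $Z_j(\tau_*)$. By (G1), at most one lies near each point of $Z_j(\tau_*)$. By minimality, exactly one does. Thus each point of $Z_j(\tau_*)$ continues to a smooth function $z(\tau)\in Z_j(\tau)$.

Locally, $z(\tau)$ is the unique intersection of any two of the five geodesics. The variables $(y,\xi_1,\xi_2,\xi_3)$ fill a product neighbourhood. On it, $z$ is a function of $(y,\xi_1,\xi_2)$ alone, of $(y,\xi_1,\xi_3)$ alone, and of $(y,\xi_2,\xi_3)$ alone. Therefore $z(\tau)=\sigma(y)$ for a smooth map $\sigma$.

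Let $\xi'_\alpha(\tau)$ be the covector of $\beta_j(y,\xi_\alpha)$ at $\sigma(y)$. We claim that
$$\xi'_\alpha\circ d\sigma(y)=\xi_\alpha . \tag{5.2}$$
The point $(\sigma(y),\xi'_\alpha)$ is obtained from $(y,\xi_\alpha)$ by Hamilton flows of $p$ for times depending smoothly on $\tau$ and, if $j=2$, by the cotangent lift of $\Psi$. These operations preserve the tautological form $\theta=\xi\,dx$ on $\{p=0\}$. For the flows, the reason is that $\theta(H_p)=2p$ and $\iota_{H_p}d\theta=-dp$ both vanish on that hypersurface. Thus $\xi'_\alpha\,d\sigma\,dy=\xi_\alpha\,dy$ as one-forms on $\mathcal T$. Since $\tau\mapsto y$ is a submersion, (5.2) follows.

For fixed $y$, the covector $\xi_1$ fills an open piece of the null cone, which spans $T_y^*M_1$. So (5.2) shows that $d\sigma(y)$ is invertible, and that its inverse transpose maps an open piece of the null cone into the null cone. For $n\ge3$, a quadratic form vanishing on such a piece is a multiple of $p$. Hence $\sigma$ is conformal. It preserves time orientation, because $\xi_\alpha$ and $\xi_\alpha'$ have the same time orientation. By (5.2), the sum $\kappa$ formed from the $\xi'_\alpha$ is also nonzero.

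Label these maps $\sigma_{j1},\dots,\sigma_{jr_j}$ in order of increasing time. Choose a neighbourhood $W$ of $y_*$ on which they are embeddings with disjoint images, and on which there is a smooth section $y\mapsto\tau(y)$ through $\tau_*$ staying close to $\tau_*$. The images are open subsets of $K\cap J^+(\Sigma_j)$, so they lie in $X_j\cap I^+(\Sigma_j)$. This proves part 1.

**Step 3: the triangular family.** We use induction on $l$, shrinking $W$ about $y_*$ finitely many times. For $y$ near $y_*$ and $e=(e_1,\dots,e_5)\in(\mathbb C^m)^5$, take beam sources
$$F_\alpha=\lambda e^{i\lambda\varphi_\alpha}\chi_\alpha Q_\alpha e_\alpha\quad\text{on }\beta_1(y,\xi_\alpha(y)),$$
as in (B2), with initial Hessians depending smoothly on $y$. We position and use them as follows.

* If $l=1$, put $F_\alpha$ in $U$, just after the crossing of $\Sigma_1$. Use the source $F_\alpha$ if $\nu=1$, and $F_\alpha+\Theta F_\alpha$ if $\nu=2$. Choose the position so that each component precedes all points of the corresponding set $Z_j$.
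* If $l>1$, put $F_\alpha$ in $W$, just **after** $y$. Use the source $\sum_{j,k}\Theta^{l-1}_{jk}F_\alpha$. By (5.2) and (B3), its $(j,k)$ term is a beam source on $\beta_j(y,\xi_\alpha(y))$. It lies after $\sigma_{jk}(y)$, and before $\sigma_{j,k+1}(y)$ if that point exists.

The cutoffs can be fixed for all $y$ in a smaller neighbourhood of $y_*$. In both cases the five sources used belong to $\mathcal C+i\mathcal C$.

By (B1), their polarizations vanish before $\Sigma_j$ and at $\sigma_{jk}(y)$ for $k<l$. If $l\le r_j$, exactly one term of each source contributes at $\sigma_{jl}(y)$. By (B2), its polarization there is an invertible linear function of $e_\alpha$.

Expand multilinearly and apply Lemma 5. Terms involving both components of $M$ vanish. We obtain reachable sources
$$\mu(y,e)=\sum_j\sum_{k\ge l}c_{jk}(y,e)\,\delta_{\sigma_{jk}(y)} .$$
The coefficients are smooth in $y$, because the Hessians and polarizations solve ODEs depending smoothly on $y$.

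Fix $j$ with $l\le r_j$. Given a real vector $c$ over $\sigma_{jl}(y_*)$, choose $e$ so that all five polarizations there equal $c$. Since $\kappa\ne0$, formula (3.6) makes $c_{jl}(y_*,e)$ a nonzero multiple of $B(c,c,B(c,c,c))$.

Let $\mathcal V$ be the real span of the real and imaginary parts of the families $\mu(\cdot,e)$. It is finite-dimensional, as $\mu$ is multilinear in $e$. By (N2), taking the coefficient at $\sigma_{jl}(y_*)$ maps $\mathcal V$ onto that fibre. A generic $m$-tuple $\mu_1,\dots,\mu_m$ in $\mathcal V$ is therefore mapped to a basis, simultaneously for all $j$ with $l\le r_j$. After shrinking $W$, this holds at every $y\in W$.

Let $F\in C_c^\infty(W;E_1)$ have components $F^1,\dots,F^m$ in a local frame. Then
$$\int_W\sum_aF^a(y)\,\mu_a(y)\,dV_{g_1}(y)$$
is a smooth source of the form (5.1), with $\Theta^l_{jl}$ invertible. By (2.2) and approximation by Riemann sums, it is reachable. Lemma 6 places it in $\mathcal C$. ∎

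We will twice use the following observation.

**(P)** Let $U\subset X_1$ be open. Suppose that $\overline U$ contains every point of $X_1$ reached by a future null geodesic from $U$. Then $U$ is dense in $I^+(U)\cap X_1$.

Indeed, by continuity of the geodesic flow the hypothesis extends to geodesics starting in $\overline U$. Now apply (G2).

**Proposition 8.** *No nonempty open subset of $X$ is mute.*

*Proof.* Let $U$ be the union of the mute open subsets of $X_1$. By a partition of unity, $U$ is mute. Apply Proposition 7 with $\nu=1$. Downward induction on $l$ in (5.1) shows that every $\sigma_{1l}(W)$ is mute. In particular $W\subset U$. By (P), $U$ is dense in $I^+(U)\cap X_1$.

The density $v[\emptyset]=G^th$ vanishes on $U$ and outside $K$. It thus vanishes on a dense subset of $I^+(U)$, and hence on all of $I^+(U)$. So $h=P^tv[\emptyset]$ vanishes on $I^+(U)$. But if $U\subset I^-(\operatorname{supp}h)$ is nonempty, the open set $I^+(U)$ meets $\operatorname{supp}h$. Therefore $U=\emptyset$. The same argument applies in $X_2$. ∎

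## 6. Matches are equivalences

A match cannot send a point of $X_1$ outside $K$, since a neighbourhood of that point would then be mute. Its base map is open, so it sends points of $X_1$ into $X_2$. The converse holds by symmetry. In particular,
$$\Omega':=\Omega\cap X_1=\Omega\cap X_2 . \tag{6.1}$$
From now on we restrict all matches to $X_1$ and $X_2$.

**Proposition 9.** *Every match $\Theta$, over $\Psi:W\to W'$, belongs to an equivalence $(\Psi,\Phi,\Theta)$. For every nonempty list $\mathbf H$ from $\mathcal C$,*
$$u_2[\mathbf H]=\Phi\,u_1[\mathbf H]\quad\text{on }W'. \tag{6.2}$$
*In particular, $H_2=\Theta H_1$ on $W'$ for every $H\in\mathcal C$.*

*Proof.* Use $\Psi$ and $\Theta$ to identify $W$ with $W'$ and the bundles over them. All lists in this proof are from $\mathcal C$. By (2.2) and silence, the two components of $v[\mathbf H]$ are opposite on $W$. We write $v[\mathbf H]$ for the first one.

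*Nonvanishing.* Let $W_0$ be the set of $x\in W$ such that $v[\mathbf H](x)\ne0$ for some $\mathbf H$. We claim that $W_0$ is dense.

Suppose that all $v[\mathbf H]$ vanish on an open set $A\subset W$. A tree having a leaf supported in $M_1$ involves only the $M_1$ components of its other leaves. So for $k\ge1$ and $F_1,\dots,F_k\in C_c^\infty(A;E_1)$,
$$\Lambda[F_1,\dots,F_k,\mathbf H]=\Lambda[F_1,F_2+\Theta F_2,\dots,F_k+\Theta F_k,\mathbf H]=0 .$$
By maximality of $\mathcal C$, the set $A$ is mute. By Proposition 8, it is empty.

*The conformal class.* Apply (3.3) to sources of the form $F+\Theta F$. The left side vanishes. Since $\psi$ and the $w_i$ are arbitrary, we get the pointwise identity
$$\frac{\langle v[\mathbf H],B_1(a,b,c)\rangle}{p_1(\xi)^3}=\frac{\langle v[\mathbf H],B_2(a,b,c)\rangle}{p_2(\xi)^3}$$
for all $\xi$ that are non-null for both metrics. At a point of $W_0$, condition (N1) lets us make the left numerator nonzero. Thus $p_1/p_2$ is independent of $\xi$ there.

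By density, $p_1=\rho p_2$ on $W$ for a smooth nonvanishing function $\rho$. It is positive because of the signatures and $n\ge3$. So $g_2=\rho g_1$, and
$$\langle v[\mathbf H],B_1(a,b,c)\rangle=\rho^3\langle v[\mathbf H],B_2(a,b,c)\rangle . \tag{6.3}$$

*The solutions.* Put $e[\mathbf H]=u_1[\mathbf H]-\rho^{-1}u_2[\mathbf H]$. Applying (3.4) in the same way and using (6.3) gives
$$\sum_{\substack{\mathbf H=\mathbf H'\sqcup\mathbf H''\\ \mathbf H'\ne\emptyset}}\langle v[\mathbf H''],B_1(a,b,e[\mathbf H'])\rangle=0 . \tag{6.4}$$
Fix $x\in W_0$ and suppose that some $e[\mathbf H](x)$ is nonzero. Let $k\ge0$ and $l\ge1$ be the least lengths of lists on which $v[\cdot](x)$ and $e[\cdot](x)$, respectively, are nonzero.

Write $H^k$ for $k$ copies of $H$. The maps $H\mapsto v[H^k](x)$ and $H\mapsto e[H^l](x)$ are nonzero polynomials on $\mathcal C$. Choose $H$ where both are nonzero. For $\mathbf H=H^{k+l}$, identity (6.4) reduces to
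$$\langle v[H^k](x),B_1(a,b,e[H^l](x))\rangle=0\qquad\text{for all }a,b .$$
This contradicts (N1). By density, (6.2) holds with $\Phi=\rho\Theta$.

*The operators.* For $w\in C_c^\infty(W;E_1)$, take $H=P_1w+\Theta P_1w\in\mathcal C$. Then $u_1[H]=w$, so $u_2[H]=\Phi w$ on $W'$. Applying $P_2$ gives $P_2\Phi w=\Theta P_1w$.

Next apply $P_2$ to (6.2) for the list $(H,H,H)$. By (2.1), we get $B_2(\Phi w,\Phi w,\Phi w)=\Theta B_1(w,w,w)$. Applying $P_2$ to (6.2) for an arbitrary one-element list gives the last assertion of the proposition.

*Time orientation.* Take a beam source $F$ in $W$ as in (B2). By (6.2), the waves $G_1F$ and $G_2\Theta F$ leave the source along the same half of the geodesic. By (B1) and (B2), that half is the future half for each metric. ∎

**Proposition 10.** *All matches are restrictions of a single match $\Psi:U_1\to U_2$. The set $U_j$ is dense in $O_j:=I^+(U_j)\cap X_j$.*

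*Proof.* Consider matches with domains $W,\tilde W$ and associated maps $(\Psi,\Phi)$, $(\tilde\Psi,\tilde\Phi)$. For $w\in C_c^\infty(W;E_1)$, the source $P_1w+P_2\Phi w$ belongs to $\mathcal C$. Its linear wave is $w+\Phi w$ on all of $M$. By (6.2) for the second match,
$$(\Phi w)(\tilde\Psi x)=\tilde\Phi\,w(x)\qquad(x\in\tilde W),$$
where $w$ and $\Phi w$ are extended by zero.

Take $w$ nonzero at a point $z\in W$ and with arbitrarily small support. We see that $\tilde\Psi x=\Psi z$ if and only if $x=z$, and that then $\tilde\Phi_x=\Phi_x$. So the matches glue to a bundle isomorphism over an injective local diffeomorphism. By a partition of unity, this is a match.

Now apply Proposition 7 to it, with $\nu=2$. If $r_1\ne r_2$, then (5.1) with $l=\max(r_1,r_2)$ produces a nonempty mute subset of $X$. This is impossible, so $r_1=r_2$.

We claim that each $\Theta^l_{2l}(\Theta^l_{1l})^{-1}$ is a match from $\sigma_{1l}(W)$ to $\sigma_{2l}(W)$. Assume this for all indices greater than $l$. Apply the last assertion of Proposition 9 to the source (5.1) and to the match with index $k>l$. It shows that $\Theta^l_{2k}F$ is the image of $\Theta^l_{1k}F$ under that match. Hence $\Theta^l_{1k}F+\Theta^l_{2k}F\in\mathcal C$.

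Subtracting these terms from (5.1) leaves $\Theta^l_{1l}F+\Theta^l_{2l}F\in\mathcal C$. This proves the claim by downward induction.

In particular $W\subset U_1$. Density follows from (P) and symmetry. ∎

## 7. From a dense set to the whole region

**Proposition 11.** *The equivalence $U_1\to U_2$ extends to an equivalence $O_1\to O_2$.*

*Proof.* The sets $O_j$ are open and causally convex.

**Step 1: light rays.** Suppose that $\Psi,\Phi$ extend to a diffeomorphism and a bundle isomorphism between open sets $A_j$, where $U_j\subset A_j\subset O_j$. By density, the extension is an equivalence. We claim that
$$G_2\Theta F=\Phi G_1F\quad\text{on }A_2,\qquad F\in C_c^\infty(A_1;E_1). \tag{7.1}$$
For $F$ supported in $U_1$, this follows from (6.2) and continuity. Thus for every $E_2^*$-valued test density $\eta$ on $A_2$, we have $\Theta^*G_2^t\eta=G_1^t\Phi^*\eta$ on $U_1$. By continuity this holds on $A_1$, which proves (7.1).

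Applying (7.1) to a beam source placed just after a point $x\in A_1$, and using (B1)–(B3), gives the following.

**(R)** If a future null geodesic $\gamma$ from $x\in A_1$ passes through $y\in A_1$, then the future null geodesic from $\Psi x$ with direction $d\Psi(\dot\gamma)$ passes through $\Psi y$.

The geodesic is allowed to leave $A_1$ between $x$ and $y$.

**Step 2: chronological order.** Let $x\ll y$ be points of $U_1$, and join them by a broken null geodesic. It lies in $O_1$. Subdivide it into short segments. Each segment then runs from a point $z$ to $\exp_zY(z)$, where $Y$ is a local future null vector field and $z\mapsto\exp_zY(z)$ is a local diffeomorphism.

Varying the initial point gives a family of broken null geodesics. Each vertex depends on the initial point by a local diffeomorphism. Since $U_1$ is open and dense in $O_1$, there are initial points arbitrarily close to $x$ for which all vertices lie in $U_1$. By (R) and closedness of $\le$, we get $\Psi x\le\Psi y$.

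Apply this with $y$ replaced by a slightly earlier point $y'$ on a short timelike curve in $U_1$. Then $\Psi x\le\Psi y'\ll\Psi y$. By symmetry,
$$x\ll y\iff\Psi x\ll\Psi y\qquad(x,y\in U_1). \tag{7.2}$$

**Step 3: continuous extension.** Let $y_k\in U_1$ tend to $y\in O_1$. Choose $y^\pm\in U_1$ with $y^-\ll y\ll y^+$. By (7.2), the points $\Psi y_k$ eventually lie in the compact set $J^+(\Psi y^-)\cap J^-(\Psi y^+)\subset O_2$. Let $z$ be a limit point.

If $a\in U_1$ and $a\ll y$, choose $a'\in U_1$ with $a\ll a'\ll y$. Then $\Psi a\ll\Psi a'\le z$, so $\Psi a\ll z$. The converse is proved in the same way. Therefore
$$I^-(z)\cap U_2=\Psi(I^-(y)\cap U_1).$$
If $z'\in O_2$ satisfies the same identity, approximating $z$ by points of $I^-(z)\cap U_2$ gives $z\le z'$. By symmetry $z'\le z$, so $z=z'$.

Thus $\Psi$ has a limit at every point of $O_1$, and extends continuously. The same holds for $\Psi^{-1}$. The extension is therefore a homeomorphism $\Psi:O_1\to O_2$.

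**Step 4: smoothness.** Let $A_1\supset U_1$ be the open set of points of $O_1$ near which $\Psi$ is a diffeomorphism and $\Phi$ extends to a smooth bundle isomorphism. Step 1 applies to $A_1$ and $A_2=\Psi(A_1)$. Let $y\in O_1$ lie on a future null geodesic $\gamma$ from $x\in A_1$, with $y\ne x$. We show that $y\in A_1$.

Take a small spacelike hypersurface $\Sigma\subset A_1$ through $x$ such that $\Sigma$ and $\Psi(\Sigma)$ are acausal. For $z$ near $y$, choose two distinct null geodesics from $\Sigma$ to $z$, close to $\gamma$ and depending smoothly on $z$. Transfer their initial data by $d\Psi$. This gives two distinct null geodesics in $M_2$ depending smoothly on $z$.

By (R), both pass through $\Psi z$ when $z\in U_1$. By continuity, they do so for all $z$ near $y$. By (G1), $\Psi$ is smooth near $y$.

By (B2), there are beam sources $F_1,\dots,F_m$ near $x$, with $\lambda$ large and fixed, such that the $G_1F_a$ form a frame of $E_1\otimes\mathbb C$ near $y$. The identities $\Phi G_1F_a=G_2\Theta F_a$ then extend $\Phi$ smoothly near $y$. The extension is real by density.

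We have also shown that $\Psi y$ lies on a future null geodesic from $A_2$. So the same argument applies to $\Psi^{-1}$ and $\Phi^{-1}$ near $\Psi y$. Hence $y\in A_1$. By (G2), $A_1=O_1$. ∎

## 8. Proofs of the main results

**Proof of Theorem 1 for smooth detectors.** Assume (a). By (6.1), $\Omega\cap D_j=\Omega'$ for both $j$. The equivalence of Proposition 11 extends the identity match over $\Omega'$. Each $D_j$ is the chronological future of $\Omega'$ within $O_j$, so $\Psi(D_1)=D_2$.

Silence gives
$$G_1^th_1=\Theta^*G_2^th_2 \tag{8.1}$$
on $U_1$, and hence on $O_1$. Pairing this with $P_1w$ gives $h_1(w)=h_2(\Phi w)$. This proves (b). Every component of $D_1$ meets $\Omega'$, so uniqueness follows from (G3).

Assume (b). The set $D_2$ is causally convex, hence globally hyperbolic. On it, $\Phi u^1_{\varepsilon f}$ and $u^2_{\varepsilon f}$ solve the same equation. Their supports meet the causal past of each point of $D_2$ in a compact subset of $D_2$. Their difference solves a homogeneous linear wave equation, so it vanishes [BGP, Theorem 3.1.1].

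Finally, $u^j_{\varepsilon f}$ vanishes outside $I^+(\Omega)$, and the measure $h_j$ is concentrated on $I^-(\operatorname{supp}h_j)$. So $h_j(u^j_{\varepsilon f})$ is an integral over $D_j$, and (a) follows. ∎

**Proof of Corollary 2.** Apply Theorem 1 to each smooth detector $h$ supported in $\Omega_{\rm out}$. The resulting regions $D_j(h)$ cover $D_j$. Every component of $D_j(h)\cap D_j(h')$ meets $\Omega$. By (G3), the equivalences glue, and so do their inverses.

Let $x\in\Omega_{\rm out}\cap D_1$. Take $h$ nonzero at $x$ and supported in a small neighbourhood of $x$. Then $h(\Phi w)=h(w)$ for all $w$ supported near $x$. This forces $\Psi x\in\operatorname{supp}h$, and hence $\Psi x=x$. Varying $h$ then gives $\Phi_x=\mathrm{id}$. ∎

**Proof of Corollary 3.** The identity for $N$ gives $|\Phi u|^2=\rho^{-1}|u|^2$, so $\mathsf U$ is a real isometry. Pull system 2 back by $(\Psi,\mathsf U)$. Then $g_2=\rho g_1$ and $P_2(\rho^{-1/2}u)=\rho^{-3/2}P_1u$. For any connection, conformal covariance gives
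$$(\Box_{g_2,\nabla}+c_nR_2)\big(\rho^{-\frac{n-2}4}u\big)=\rho^{-\frac{n+2}4}(\Box_{g_1,\nabla}+c_nR_1)u .$$
Combining the two identities yields
$$P_1=\Box_{g_1,\ \nabla^{(2)}+\frac{n-4}4d\log\rho}+c_nR_1+\rho(V_2-c_nR_2).$$
Uniqueness of the connection and potential of $P_1$ gives (1.1).

Both complex structures are therefore parallel for $\nabla^{(1)}$. They agree over $\Omega\cap D_1$, which meets every component of $D_1$. So they agree everywhere, and $\mathsf U$ is unitary.

In case (i), the difference of the connections is skew-Hermitian, so $(n-4)\,d\rho=0$. As $\rho=1$ on $\Omega\cap D_1$, the claims follow. In case (ii), the rigidity of conformal maps used in (G3) gives $\Psi=\mathrm{id}$, and hence $\rho=1$. ∎

## 9. Curve detectors

We complete the proof of Theorem 1 when one or both detectors are curve detectors. Let $S\subset M$ be the union of the supports of the curve detectors. It is compact and has measure zero.

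The wave front set of $h$ is conormal to timelike curves, so it contains no null covectors. By microlocal ellipticity and propagation of singularities, $G^t$ does not enlarge such a wave front set. Multiplication by smooth sections does not enlarge it either. Hence **every $v[\mathbf H]$ is smooth off $S$**.

Modulo a smooth section, $G^th$ is a pseudodifferential operator of order $-2$ applied to the measure $h$. The kernel of such an operator is $O(|x-y|^{2-n})$. Hence **$G^th\in L^1_{\rm loc}$**.

Smoothness of $h$ was used only in the following places.

1. *Point sources.* We now allow them only off $S$. Then (2.2) and the definition of reachability make sense, and Lemma 6 is unchanged.

2. *Lemma 4.* Its proof gives convergence of the sections $u[\cdots]$ in $C^\infty_{\rm loc}$. So the lemma holds with the integrals read as distributional pairings.

3. *Lemma 5.* It holds when the five geodesics miss $S$. Choose the beam amplitudes supported away from $S$, so that their products with the branch containing $h$ are smooth. Errors in that branch are $O(\lambda^{-\infty})$ in a fixed local Sobolev space. They remain so after applying $G^t$ or multiplying by the other branches, which are smooth with all derivatives polynomially bounded in $\lambda$.

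4. *Proposition 7.* The null geodesics crossing the interior of $\Sigma_j$ form a manifold of dimension $2n-3$. Those meeting $S$ form a closed subset contained in a smooth image of a manifold of dimension $n-1$. As $n\ge3$, this subset is nowhere dense. The map from $\Gamma$ to each of these manifolds of geodesics is open. So we can shrink $\Gamma$ in Step 1 until all geodesics used, in both components, miss $S$. The rest of the proof is unchanged.

5. *Proposition 9.* Work at points outside $S\cup\Psi^{-1}(S)$, which form a dense open set. The conclusions $p_1=\rho p_2$ and (6.2) involve only smooth objects, so they extend by continuity.

6. *Proposition 8 and identity (8.1).* Continuity gives the required identities for $G^th$ outside a closed set of measure zero. Local integrability then gives them as identities of distributions.

This proves Theorem 1 in full. ∎
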